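\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\lpopt}{\mathrm{LP}_{\mathrm{opt}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Constant-Factor Approximation Algorithms for\\ Capacitated Network Design and Flexible Graph Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give constant-factor approximation algorithms for two network design problems in which edges contribute unequally to a cut.

The Cap-$k$-ECSS problem asks for a cheapest spanning subgraph of a capacitated graph in which every cut has capacity at least $k$. We give a deterministic $O(1)$-approximation algorithm and show that the knapsack-cover relaxation has a constant integrality ratio. The best previous ratios were $O(\log k)$, due to Bansal, Cheriyan, Khanna and Simmons, and $O(\log n)$, due to Chakrabarty, Chekuri, Khanna and Korula.

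The $(p,q)$-Flexible Graph Connectivity problem asks for a cheapest subgraph that stays $p$-edge-connected when any $q$ unsafe edges fail. We give a deterministic $O(1)$-approximation algorithm for all $p$ and $q$, improving the $O(\log n)$ ratio of Ibrahimpur and V\'egh. The same method covers every small cut of a graph by $r$ links, with a ratio independent of $r$.
\end{abstract}

\section{Introduction}

When every edge contributes one unit to each cut that contains it, iterative rounding gives a $2$-approximation for a wide range of connectivity requirements \cite{Jain01}. Two standard models drop this assumption. In \emph{capacitated network design}, edges have different capacities. In \emph{flexible graph connectivity} (FGC), some edges can fail and others cannot. For global connectivity requirements, the best general approximation ratios known in both models have been logarithmic. We show that both admit constant ratios.

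Throughout, $G=(V,E)$ is an undirected multigraph with $n$ nodes and costs $c\in\mathbb{Q}_{\ge0}^E$, and instances are assumed feasible. The cut $\delta(S)$ is the set of edges with exactly one end in $S$, where always $\emptyset\ne S\subsetneq V$. We also call $S$ itself a cut. For a vector $z$ and a set $X$ we write $z(X)=\sum_{e\in X}z_e$, and for a vector $x$ we write $c(x)=\sum_e c_ex_e$. The optimal value of the LP under discussion is $\lpopt$.

\subsection{Related Work}

Goemans et al.\ \cite{GGPSTW94} gave an $O(k)$-approximation for Cap-$k$-ECSS. Carr et al.\ \cite{CFLP00} introduced the knapsack-cover inequalities, and Chakrabarty et al.\ \cite{CCKK15} used them to obtain the ratio $O(\log n)$. Boyd et al.\ \cite{BCHI24} obtained $\min\{k,2u_{\max}\}$, where $u_{\max}$ is the largest capacity. Bansal et al.\ \cite{BCGI24} gave a constant ratio for Cover Small Cuts and deduced the ratio $O(k/u_{\min})$, where $u_{\min}$ is the smallest capacity. The work closest to ours is that of Bansal, Cheriyan, Khanna and Simmons \cite{BCKS25}. They combined knapsack-cover inequalities with Cover Small Cuts to obtain $O(\log(k/u_{\min}))$.

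The FGC model is due to Adjiashvili et al.\ \cite{AHM22}, and its $(p,q)$ version to Boyd et al.\ \cite{BCHI24}. Constant ratios were known for $q\le3$ \cite{BCHI24,BCGI24,Ban25} and for $p=1$ \cite{BCKS25}; in the latter case Nutov and Koren \cite{NK26} reach $6.542$. Chekuri and Jain \cite{CJ23} gave the ratio $O(q)$ for $p=2$, and \cite{BCKS25} related that case to covering small cuts twice. For general $p$ and $q$, Ibrahimpur and V\'egh \cite{IV25} obtained $O(\log n)$. This ratio extends to any fixed number of tiers; see Chandrasekaran, Jiang and Kalathur \cite{CJK26}.

We borrow several ideas. Our rounding lemma adapts quasi-uniform sampling \cite{Var10,CGKS12,BP12}, which Chan et al.\ \cite{CGKS12} used for capacitated tree cover. We use the polygon representation of near-minimum cuts \cite{Ben95,BG08}. Klein, Olver and Yeoh \cite{KOY26} used that representation to reduce a thin-tree problem for near-minimum cuts to a laminar family. Our reduction has a similar aim, but it must handle all scales of capacity at once and uses a different construction.

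\subsection{Capacitated Network Design and the Cap-$k$-ECSS problem}

An instance has a positive integer $k$ and integer capacities $u_e\ge1$. We may assume $u_e\le k$. For $F\subseteq E$, let $\lambda(F)=\min_S u(F\cap\delta(S))$. The goal is a cheapest $F$ with $\lambda(F)\ge k$.

\subsection{Flexible Graph Connectivity and the $(p,q)$-FGC problem}

Here each edge is safe or unsafe. A set $F$ is feasible if $(V,F)$ remains $p$-edge-connected after deleting any $q$ or fewer unsafe edges. Equivalently, in every cut $F$ has at least $p$ safe edges or at least $p+q$ edges in total.

More generally, in \emph{$h$-tier FGC} we are given $E_1,\dots,E_h\subseteq E$ and positive integers $r_1,\dots,r_h$. A set $F$ \emph{satisfies} the cut $S$ if $|F\cap E_i\cap\delta(S)|\ge r_i$ for some $i$, and $F$ must satisfy every cut. Thus $(p,q)$-FGC is a special case of $2$-tier FGC.

Finally, in \emph{$r$-Cover Small Cuts} we are given a capacitated graph, a threshold, and a set of links with costs. We seek a cheapest set of links with at least $r$ links in each cut whose capacity is below the threshold.

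\subsection{Our results}

\begin{theorem}\label{thm:cap}
There is a deterministic polynomial-time algorithm for Cap-$k$-ECSS that returns a feasible solution of cost $O(1)\cdot\lpopt$, where $\lpopt$ is the value of the knapsack-cover relaxation \eqref{lp:cap}. The constant is absolute.
\end{theorem}

\begin{theorem}\label{thm:fgc}
For every fixed $h$, there is a deterministic polynomial-time $O(1)$-approximation algorithm for $h$-tier FGC. In particular, $(p,q)$-FGC has an approximation ratio that is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:multi}
There is a deterministic polynomial-time $O(1)$-approximation algorithm for $r$-Cover Small Cuts. The ratio does not depend on $r$.
\end{theorem}

Cap-$k$-ECSS and $(p,q)$-FGC both contain the APX-hard $2$-edge-connected spanning subgraph problem \cite{Fer98}. Hence Theorems~\ref{thm:cap} and~\ref{thm:fgc} are best possible up to the value of the constants, unless $\mathrm{P}=\mathrm{NP}$. Our constants are very large, and they do not improve the small constants known for special cases such as $(1,q)$-FGC.

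\subsection{Organization of the Paper}

Section~\ref{sec:prelim} develops the common tools. Section~\ref{sec:fgc} proves Theorem~\ref{thm:fgc}. Section~\ref{sec:cap} proves Theorem~\ref{thm:cap} and can be read directly after Section~\ref{sec:prelim}. Section~\ref{sec:multi} proves Theorem~\ref{thm:multi}.

\section{Preliminaries: Tools and Overview of the Algorithms}\label{sec:prelim}

\subsection{Knapsack-Cover Inequalities}\label{sec:kc}

For $A\subseteq E$, let $D(A,S)=k-u(A\cap\delta(S))$. The relaxation of \cite{CFLP00} minimizes $c(x)$ over $x\in[0,1]^E$ subject to
\begin{equation}\label{lp:cap}
\sum_{e\in\delta(S)-A}\min\{u_e,D(A,S)\}\,x_e\ \ge\ D(A,S)\qquad\text{whenever }D(A,S)>0. \tag{KCLP}
\end{equation}
The choice $A=\emptyset$ gives the \emph{cut constraints} $\sum_{e\in\delta(S)}u_ex_e\ge k$.

We solve all our LPs by the round-or-cut method \cite{CFLP00,CCKK15}. It needs a polynomial-time routine that, given $x\in[0,1]^E$, returns either a violated constraint or a feasible edge set of cost at most $C\,c(x)$. The ellipsoid method and a binary search on the objective then give a feasible edge set of cost at most $2C\,\lpopt$.

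\subsection{Near-Minimum Cuts}

The \emph{corners} of $S$ and $T$ are $S\cap T$, $S-T$, $T-S$ and $V-(S\cup T)$. The cuts \emph{cross} if all four corners are nonempty. A family is \emph{cross-free} if no two members cross. A cross-free family induces at most $2|U|$ distinct bipartitions on any nonempty $U\subseteq V$.

For fixed $\alpha$, the cuts of weight at most $\alpha$ times the minimum can be listed in polynomial time, provided the minimum is positive \cite{NNI97}. We also need the following variant of Karger's counting argument \cite{Kar00}.

\begin{lemma}\label{lem:trace}
Suppose every cut of a graph with weights $w\ge0$ has weight at least $\lambda>0$. For $\alpha\ge1$ and nonempty $U\subseteq V$, the sets $S$ with $w(\delta(S))\le\alpha\lambda$ have at most $4(2|U|+1)^{4\alpha}$ distinct intersections with $U$.
\end{lemma}
\begin{proof}
By the Nash-Williams--Tutte tree-packing theorem, some random spanning tree contains each edge $e$ with probability at most $2w_e/\lambda$. With probability at least $1/2$, a given cut of weight at most $\alpha\lambda$ contains at most $4\alpha$ tree edges. Up to complementation, such a cut is the symmetric difference of at most $4\alpha$ fundamental cuts of the tree. The fundamental cuts are cross-free, so each tree accounts for at most $2(2|U|+1)^{4\alpha}$ intersections with $U$. Fix one cut for each intersection and average over the tree.
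\end{proof}

The \emph{crossing graph} of a family of cuts joins two cuts when they cross.

\begin{proposition}[Bencz\'ur \cite{Ben95}, Bencz\'ur and Goemans \cite{BG08}]\label{prop:polygon}
Consider a weighted graph with minimum cut value $\lambda>0$. Let $\cK$ be a connected component, with at least two members, of the crossing graph of the cuts of weight less than $6\lambda/5$. Then there are a convex polygon, a distinct diagonal for each cut in $\cK$, and a point for each node, lying inside the polygon and off these diagonals, such that:
\begin{enumerate}
\item[(i)] each cut in $\cK$ is the bipartition of the nodes made by its diagonal;
\item[(ii)] two cuts in $\cK$ cross if and only if their diagonals meet in the interior of the polygon.
\end{enumerate}
The representation can be computed in polynomial time. It is deformable: the vertices of the polygon may be moved to any convex position with the same cyclic order.
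\end{proposition}

\subsection{Reaching a Quarter of the Requirement}

A variant of Kruskal's algorithm turns the cuts that remain to be repaired into near-minimum cuts. The next lemma does not need $k$ or the capacities to be integers.

\begin{lemma}\label{lem:kruskal}
Let $0<u_e\le k$ for all $e$, and let $x\in[0,1]^E$ satisfy the cut constraints. In polynomial time we can find $H\subseteq E$ with $\lambda(H)\ge k/4$ and $c(H)\le5c(x)$.
\end{lemma}
\begin{proof}
A \emph{cluster} is a maximal node set that induces a subgraph of $(V,H)$ with no cut of capacity below $k/4$. The clusters partition $V$. Start with $H=\emptyset$, scan the edges by nondecreasing $c_e/u_e$, and add an edge to $H$ if its ends lie in different clusters.

The edges of $H$ that run among any $j$ clusters have total capacity at most $(j-1)k/4$. Indeed, for $j\ge2$ the union of these clusters has a cut of capacity below $k/4$. This cut splits no cluster, so we can apply induction to its two sides. Adding an edge merges at most one group of clusters. If $j\ge2$ clusters merge, the edges that become internal have capacity at most $(j-1)k/4+k\le(j-1)5k/4$.

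Fix $\theta\ge0$ and let $E_\theta=\{e:c_e/u_e>\theta\}$. Suppose there are $r\ge2$ clusters once $E-E_\theta$ has been scanned. The sum of $u_ex_e$ over edges between clusters is at least $rk/2$. The scanned edges among these belong to $H$, so they contribute at most $(r-1)k/4$. Hence $\sum_{e\in E_\theta}u_ex_e\ge rk/4$. In particular, the scan ends with one cluster. Every edge of $H\cap E_\theta$ therefore becomes internal in a later merge, which gives
\[
u(H\cap E_\theta)\le(r-1)5k/4\le5\sum_{e\in E_\theta}u_ex_e .
\]
This also holds for $r=1$. Integrating over $\theta$ gives $c(H)\le5c(x)$.
\end{proof}

\subsection{Rounding by Repeated Halving}

The next lemma combines bit-by-bit rounding \cite{LSV86} with the forcing step of quasi-uniform sampling \cite{Var10,CGKS12}. Its input is a set $L$ with costs and a list of pairs $(X,W)$ with $X\subseteq W\subseteq L$.

Call the list \emph{$a$-testable} if the following holds for every $O\subseteq L$ and every integer $t\ge2$. In time polynomial in $t$ and the input size, we can assign to each $e\in O$ at most $t^a$ subsets of $O$, called \emph{tests}, each of size at most $at$, with this property:
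\begin{quote}
Declare arbitrary tests to be \emph{bad} and the others \emph{good}. Call $e$ \emph{flagged} if a bad test is assigned to it. Then, for every pair with $|W\cap O|\le t$, each of $X\cap O$ and $W\cap O$ is a disjoint union of flagged elements and at most $a$ good tests.
\end{quote}

\begin{lemma}\label{lem:halving}
Fix $a\ge1$ and $\eps\in(0,1)$. Given an $a$-testable list and $y\in[0,1]^L$, we can find in deterministic polynomial time a set $Z\subseteq L$ with $c(Z)=O_{a,\eps}(1)\cdot c(y)$ such that
\[
|Z\cap X|\ \ge\ y(X)-\eps\,(y(W)+1)\qquad\text{for every pair }(X,W).
\]
\end{lemma}
\begin{proof}
Let $\gamma_i=2a\,2^{-i/3}$. Choose a constant $i_0\ge1$ such that $\prod_{i>i_0}(1+\gamma_i)\le1+\eps/2$ and
\begin{equation}\label{eq:tail}
\sum_{j\ge i}2^{aj+1}\exp\!\big(-2^{j/3}/(2a)\big)\le4^{-i}\qquad\text{for all }i>i_0 .
\end{equation}
Let $i_1\ge i_0$ be least with $2^{i_1}\ge2|L|/\eps$. Round $y$ down to multiples of $2^{-i_1}$, which lowers each $y(X)$ by at most $\eps/2$. Set $Z=\emptyset$.

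We run phases $i=i_1,i_1-1,\dots,i_0+1$. In phase $i$, all $y_e$ are multiples of $2^{-i}$. Let $O$ be the set of elements with odd multiples. Form the tests for $O$ and each $t\in\{2^i,2^{i+1},\dots,2^{i_1}\}$, and choose signs $\sigma\in\{-1,1\}^O$ as described below. A test $P$ formed for $t$ is bad if $|\sigma(P)|>t^{2/3}$. If $e\in O$ is flagged for some $t$, add it to $Z$ and set $y_e=0$. Otherwise add $2^{-i}\sigma_e$ to $y_e$. After the last phase, add the support of $y$ to $Z$.

\emph{Coverage.} Fix a pair and a phase $i$. Let $t$ be the least power of two with $t\ge\max\{2^i,|W\cap O|\}$, so that $t\le2^{i+1}(y(W)+1)$. An element $e\in O$ changes its contribution to $|Z\cap X|+y(X)$ by at least $2^{-i}\sigma_e$, and it changes its contribution to $y(W)$ by at most $2^{-i}\sigma_e$. For a flagged element these changes are also nonnegative and nonpositive, respectively. By testability, $|Z\cap X|+y(X)$ falls, and $y(W)$ rises, by at most
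\[
a\,2^{-i}t^{2/3}\le\gamma_i\,(y(W)+1).
\]
The total loss over all phases is thus at most $\prod_i(1+\gamma_i)-1\le\eps/2$ times the initial value of $y(W)+1$. Together with the initial rounding, this proves the required bound.

\emph{Cost.} Let $\Phi=c(Z)+2^{i_0}c(y)$, and let $N_e$ count the bad tests assigned to $e$ in phase $i$. The phase increases $\Phi$ by at most $\sum_{e\in O}c_e(N_e+2^{i_0-i}\sigma_e)$. For independent uniform signs, Hoeffding's inequality and \eqref{eq:tail} bound the expectation of this sum by $4^{-i}c(O)\le2^{-i}\Phi$. Its conditional expectations are sums of binomial tail probabilities, so we can choose signs deterministically that meet this bound. Hence $\Phi$ grows by a factor less than $3$ overall. After the last phase every nonzero $y_e$ is at least $2^{-i_0}$, so the output costs at most $\Phi$.
\end{proof}

\subsection{Overview of Our Approximation Algorithms}

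For FGC, Lemma~\ref{lem:kruskal} leaves only cuts within a constant factor of the minimum. We show that such cuts form a testable list, so Lemma~\ref{lem:halving} preserves a constant fraction of the LP value in all of them at once.

For Cap-$k$-ECSS, preserving the number of edges is not enough, because a cut with a large deficiency may need an edge of large capacity. The algorithm of \cite{BCKS25} treats the capacity scales one at a time and pays for the LP solution at each scale. We instead group cuts by the slack in their knapsack-cover inequalities. For the cuts of nearly minimum slack, we construct one cross-free family that serves all capacity scales. Each of these cuts shares a constant fraction of its useful LP value with a member of the family. One application of Lemma~\ref{lem:halving} repairs all of them. The minimum slack then grows by a constant factor, so the costs of successive rounds form a geometric series.

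\section{$O(1)$-Approximation Algorithm for $(p,q)$-FGC}\label{sec:fgc}

The algorithm rests on the following rounding lemma.

\begin{lemma}\label{lem:nearmin}
Fix $\alpha\ge1$. Let $H$ be a weighted graph on $V$ whose cuts all have weight at least $\lambda>0$. Let $L$ be a set of links on $V$ with costs, and let $y\in[0,1]^L$. In deterministic polynomial time we can find $Z\subseteq L$ with $c(Z)=O_\alpha(1)\cdot c(y)$ such that
\[
|Z\cap\delta_L(S)|\ \ge\ \tfrac34\,y(\delta_L(S))-\tfrac14
\]
for every cut $S$ of weight at most $\alpha\lambda$ in $H$. Here $\delta_L(S)$ is the set of links across $S$.
\end{lemma}

By Lemma~\ref{lem:halving} with $\eps=1/4$, it suffices to show that the pairs $X=W=\delta_L(S)$ are $O_\alpha(1)$-testable. Fix $O\subseteq L$ and $t\ge2$. Form an auxiliary graph from the edges of $H$ and the links of $O$. An edge of weight $w$ in $H$ gets weight $\min\{1,w/\lambda\}$, and each link gets weight $1/t$. In the next two subsections, $\delta$ refers to this graph, $d(S)$ is the weight of a cut, and $d(X,Y)$ is the weight between disjoint sets. Every cut has $d(S)\ge1$.

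Put $\rho=\alpha+1$ and call $T$ \emph{small} if $d(T)\le\rho$. Every cut that matters for this $O$ and $t$ is small. Hidden constants depend only on $\alpha$.

\subsection{A Hierarchy of Node Sets}

We build a decomposition in the style of R\"acke \cite{Rac02}. A cut \emph{splits} $Y$ if both of its sides meet $Y$. Call $Y$ \emph{linked} if every partition of $Y$ into nonempty sets $Y_1,Y_2$ satisfies
\[
d(Y_1,Y_2)\ \ge\ \tfrac12\min\{d(Y_1,V-Y),\,d(Y_2,V-Y)\}.
\]
Since $d(Y_1),d(Y_2)\ge1$, every such partition of a linked set has
\begin{equation}\label{eq:third}
d(Y_1,Y_2)\ge1/3 .
\end{equation}
Singletons and $V$ are linked. Let $b=5\rho\,2^{15\rho}+1$.

\begin{lemma}\label{lem:hier}
In polynomial time we can find a laminar family $\cH$ of linked sets, containing $V$ and all singletons, such that:
\begin{enumerate}
\item[(a)] every member $Y\ne V$ with $|Y|\ge2$ has $d(Y)\le5\rho$;
\item[(b)] if a small cut splits $Y\in\cH$, then one of its sides meets at most $2b$ children of $Y$, and each of these children $X$ has $d(X)\le b$.
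\end{enumerate}
\end{lemma}
\begin{proof}
First, any nonempty $U\ne V$ with $d(U)\le5\rho$ has a partition into at most $2^{15\rho}$ linked sets $X$, each with $d(X)\le5\rho$. To see this, suppose $U_1,U_2$ violate linkedness. Let $o_i=d(U_i,V-U)$ with $o_1\le o_2$. Then $d(U_1,U_2)<o_1/2$, so $d(U_1)\ge1$ gives $o_1>2/3$. Hence both $d(U_i)$ are less than $d(U)-1/3$, and recursive splitting has depth at most $15\rho$.

We construct $\cH$ from the top down. To find the children of a non-singleton $Y$, start with its partition into singletons. Suppose some union $U\ne Y$ of parts has $d(U)\le5\rho$ and $\sum_{X\subseteq U}d(X)>b$, where the sum is over parts. Then repartition $U$ as above. This lowers the sum of $d(X)$ over all parts by at least one, so the process ends after polynomially many steps, with at least two parts. All searches can be done by listing the cuts of weight at most $5\rho$. Property (a) is immediate.

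For (b), let $T$ be the side with $d(T\cap Y,V-Y)\le d(Y-T,V-Y)$. Linkedness gives $d(T\cap Y)\le3\rho$. Now modify $T\cap Y$ as follows. In each split child $X$, take whichever of $X\cap T$ and $X-T$ has less weight to $V-X$, and move it to the other side. Each move adds at most $2d(X\cap T,X-T)$ to the cut. We obtain a union $U$ of children that includes every child contained in $T$ and, if nonempty and different from $Y$, has $d(U)\le5\rho$.

By \eqref{eq:third}, at most $3\rho$ children are split, and (a) applies to each of them. If $U=Y$, then $V-T$ meets only split children, and we are done. Otherwise the children in $U$ satisfy $\sum d(X)\le b$, so there are at most $b$ of them. Every child meeting $T$ is split or lies in $U$.
\end{proof}

\subsection{The Tests}

An edge \emph{lives at} the smallest member of $\cH$ that contains both its ends. Let $T$ be small. A member $Y$ split by $T$ is \emph{regular for $T$} if $T$ splits exactly one child of $Y$, and the edges of $\delta(T)$ living at $Y$ weigh less than $1/9$. The other split members are \emph{special}.

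The split members form a subtree of $\cH$ with at most $3\rho$ leaves, by \eqref{eq:third}. It has at most $3\rho$ branching nodes. At most $9\rho$ members have weight $1/9$ or more of $\delta(T)$ living at them. So there are at most $15\rho$ special members. The regular members form at most $15\rho$ \emph{runs}, that is, maximal child-to-parent paths, because each run lies directly above a special member.

\emph{Tests of the first kind.} Let $X$ be a child of $Y$ with $d(X)\le b$. Let $O(X)$ be the set of links of $O$ between $X$ and $Y-X$, so $|O(X)|\le bt$. For each small $T$, form the test consisting of the links of $O(X)$ whose end in $X$ lies in $T$ and whose other end does not. Assign all these tests to every link in $O(X)$. By Lemma~\ref{lem:trace} there are $t^{O(1)}$ of them, and each link lies in at most two sets $O(X)$.

By Lemma~\ref{lem:hier}(b), the links of $O\cap\delta(T)$ living at any one member are a disjoint union of at most $2b$ such tests. Each of these tests is good or consists of flagged links.

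\emph{Tests of the second kind.} Suppose a small $T$ splits $Y\ne V$, and all members on the path from the parent of $Y$ up to $Y'$ are regular for $T$. Let $F(T,Y,Y')$ be the set of links of $O\cap\delta(T)$ living on that path. It has size at most $\rho t$. Assign it to every link living at $Y$.

\begin{claim}\label{clm:future}
For each $Y$, there are $t^{O(1)}$ distinct tests $F(T,Y,Y')$.
\end{claim}
\begin{proof}
For an edge in $\delta(Y)$, call its end in $Y$ its \emph{inner end}. Two small sets $T,T'$ that split $Y$ are \emph{close} if $T\sd T'$ contains no inner end of a link of $O$, and the edges of $\delta(Y)$ with inner end in $T\sd T'$ weigh less than $1/9$.

Suppose $T,T'$ are close and the path from the parent of $Y$ up to $Y'$ is regular for both. We show that $T\sd T'$ misses $Y'-Y$. Otherwise, let $Y''$ be the first member on the path for which $N=(T\sd T')\cap(Y''-Y)$ is nonempty. Both cuts split only the child of $Y''$ that contains $Y$, and $N$ misses that child. So $N$ is a union of children, and the edges between $N$ and $Y''-N$ live at $Y''$. Each such edge lies in $\delta(T)\cup\delta(T')$ or has an inner end in $T\sd T'$. Their total weight is less than $2/9+1/9$, contradicting \eqref{eq:third}. It follows that $F(T,Y,Y')=F(T',Y,Y')$.

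Scan the small sets that split $Y$ by nonincreasing length of their regular path above $Y$. Keep a set unless it is close to one already kept. By the previous paragraph, the kept sets produce all the tests. The tests of one set are nested, so each kept set produces at most $\rho t+1$ of them.

Suppose $M$ sets are kept. Let $U$ consist of the inner ends of the at most $5\rho t$ links in $O\cap\delta(Y)$, together with the inner ends of $s=\lceil90\rho\ln M\rceil+1$ independent random edges of $\delta(Y)$, chosen in proportion to weight. Two kept sets have the same intersection with $U$ with probability at most $e^{-s/(45\rho)}\le M^{-2}$. So for some $U$ all $M$ intersections differ. Lemma~\ref{lem:trace} gives $M\le4(10\rho t+2s+1)^{4\rho}$, and hence $M=t^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nearmin}]
Each link has $t^{O(1)}$ tests of size $O(t)$, and they can be listed in polynomial time. It remains to decompose $O\cap\delta(T)$ for a small $T$. At special members use tests of the first kind. For a run $Y_1\subset\dots\subset Y_r$, let $j$ be least such that $j=r$ or $F(T,Y_j,Y_r)$ is good. All links living at $Y_1,\dots,Y_{j-1}$ are flagged. At $Y_j$ use tests of the first kind. The remaining links of the run, if any, form one good test. In total we use $O(1)$ good tests.
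\end{proof}

\subsection{The Rounding Algorithm}

Consider $h$-tier FGC, and delete the edges that lie in no $E_i$. Give $e$ the capacity $u_e=\max\{1/r_i:e\in E_i\}$. Let $D_i(A,S)=r_i-|A\cap E_i\cap\delta(S)|$. Our LP has $x\in[0,1]^E$, the cut constraints $\sum_{e\in\delta(S)}u_ex_e\ge1$, and the inequalities
\begin{equation}\label{lp:fgc}
\sum_{i=1}^h\frac{x\big((E_i\cap\delta(S))-A\big)}{D_i(A,S)}\ \ge\ 1\qquad\text{whenever $A\subseteq E$ does not satisfy $S$}
\end{equation}
from \cite{CJK26}; see also \cite{IV25}. These are valid, since for a feasible edge set one of the terms is at least $1$.

\begin{proof}[Proof of Theorem~\ref{thm:fgc}]
Given $x$, check the cut constraints by a minimum-cut computation. Apply Lemma~\ref{lem:kruskal} with $k=1$ to obtain $H$ with $\lambda(H)\ge1/4$. Every cut not satisfied by $H$ has capacity less than $h$ in $H$. List these cuts, and check \eqref{lp:fgc} for them with $A=\{e:x_e\ge1/(2h)\}$. If a check fails, return the violated constraint.

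Otherwise, for each $i$ apply Lemma~\ref{lem:nearmin} with $\lambda=1/4$, $\alpha=4h$, $L=E_i-A$ and $y=2hx$, obtaining $Z_i$. Return $H\cup A\cup Z_1\cup\dots\cup Z_h$, which costs $O_h(1)\cdot c(x)$.

If neither $H$ nor $A$ satisfies $S$, then some term $i$ in \eqref{lp:fgc} is at least $1/h$. For this $i$,
\[
|Z_i\cap\delta(S)|\ge\tfrac32D_i(A,S)-\tfrac14\ge D_i(A,S),
\]
so $A\cup Z_i$ satisfies $S$. The method of Section~\ref{sec:kc} completes the proof.
\end{proof}

\section{$O(1)$-Approximation Algorithm for Cap-$k$-ECSS}\label{sec:cap}

Let $x\in[0,1]^E$ and $A=\{e:x_e\ge1/400\}$. We assume that $x$ satisfies the cut constraints, and that it satisfies \eqref{lp:cap} for this one set $A$ and all $S$. Section~\ref{sec:solve} shows how to check this.

For $\ell>0$ and $X\subseteq E$, define
\[
m_\ell(X)=\sum_{e\in X}x_e\min\{1,u_e/\ell\}.
\]
We repeatedly use the fact that
\begin{equation}\label{eq:scale}
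(\ell/\ell')\,m_\ell(X)\le m_{\ell'}(X)\le m_\ell(X)\qquad\text{for }\ell\le\ell'.
\end{equation}

The algorithm maintains a set $B\supseteq A$ of bought edges, a target $\kappa\le k$, and a number $\mu\ge1/2$. The edges in $L=E-B$ are called \emph{links}, and $\delta_L(S)=\delta(S)\cap L$. A cut is \emph{deficient} if
\[
D(S)=\kappa-u(B\cap\delta(S))>0 .
\]
The \emph{mass} of a deficient cut is $m_{D(S)}(\delta_L(S))$. A deficient cut is \emph{critical} if its mass is at most $\frac{33}{32}\mu$.

\begin{algorithm}[h]
\caption{$O(1)$-approximate solution to Cap-$k$-ECSS}\label{alg:cap}
\begin{enumerate}
\item Set $B\gets A\cup H$, where $H$ is given by Lemma~\ref{lem:kruskal}.
\item While $\lambda(B)<k$, run a \emph{stage}:
\begin{enumerate}
\item Set $\kappa\gets\min\{k,\frac65\lambda(B)\}$ and $\mu\gets\frac12$.
\item While some cut is deficient, run a \emph{round}: find $Z$ by Lemma~\ref{lem:round},\\ then set $B\gets B\cup Z$ and $\mu\gets\frac{65}{64}\mu$.
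\end{enumerate}
\item Return $B$.
\end{enumerate}
\end{algorithm}

The following invariants hold at the start of every round. The first is immediate, and the second is proved in Section~\ref{sec:total}.
\begin{enumerate}
\item[(I1)] $\kappa\le\frac65\lambda(B)$.
\item[(I2)] Every deficient cut has mass at least $\mu$.
\end{enumerate}

\subsection{A Cross-Free Family for the Critical Cuts}

\begin{lemma}\label{lem:crossfree}
Assume (I1) and (I2). In polynomial time we can find a cross-free family $\cL$ and, for each critical cut $T$, a set $Q_T\in\cL$ and a number $\ell_T\ge D(T)$ such that
\begin{equation}\label{eq:goal}
m_{\ell_T}(\delta_L(Q_T))\le3\mu
\qquad\text{and}\qquad
m_{\ell_T}\big(\delta_L(Q_T)\cap\delta_L(T)\big)\ge\mu/100 .
\end{equation}
\end{lemma}

The rest of this subsection is the proof. We measure all quantities $m_\ell$ in units of $\mu$, so that $\mu=1$. By (I2) and \eqref{eq:scale},
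\begin{equation}\label{eq:feas}
m_\ell(\delta_L(Q))\ge1\qquad\text{for every cut $Q$ and }0<\ell\le D(Q).
\end{equation}
By (I1), deficient cuts have capacity less than $\frac65\lambda(B)$ in $B$. We treat each component $\cK$ of the crossing graph of all such near-minimum cuts separately. If $\cK$ consists of one critical cut $T$, take $Q_T=T$ and $\ell_T=D(T)$. Now suppose $|\cK|\ge2$.

\paragraph{The drawing.}
Take the polygon of Proposition~\ref{prop:polygon}, with rational vertices chosen so that no three diagonals meet in its interior. Keep only the diagonals of critical cuts. An interior point on two of them is a \emph{junction}. Draw each edge of $E$ as a straight segment between points very close to those of its ends. Choose these points so that no edge passes through a junction and no two edges cross a diagonal at the same point.

Let $v$ be an end of a diagonal and $o$ a point on that diagonal. Write $L[v,o]$ and $B[v,o]$ for the links and bought edges that cross the segment $[v,o]$, and put
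\[
g(v,o)=\kappa/2-u(B[v,o]).
\]
If $v,\bar v$ are the two ends of the diagonal of $T$, and $o$ is on no edge, then $g(v,o)+g(\bar v,o)=D(T)$.

Suppose two diagonals with ends $v$ and $w$, respectively, meet at a junction $o$. Let $Q(v,w)$ be the set of nodes in the wedge between $[v,o]$ and $[w,o]$. This is a corner of two crossing cuts, so it is a nonempty proper subset of $V$. An edge belongs to its cut exactly when it crosses one of the two segments but not the other. Therefore
\begin{equation}\label{eq:corner}
\delta_L(Q(v,w))=L[v,o]\sd L[w,o],
\qquad
D(Q(v,w))\ge g(v,o)+g(w,o).
\end{equation}

\paragraph{Halves and winners.}
For each critical $T$, pick one end $v$ of its diagonal. Let $z$ be the first point from $v$ with $g(v,z)<D(T)/2$. It exists because $0<D(T)<\kappa$. It lies on a bought edge, so it is neither a junction nor on a link. The \emph{half} of $v$ is $[v,z)$, and the half of $\bar v$ is $[z,\bar v]$. The \emph{owner} of a junction $o$ on this diagonal is the end $t$ whose half contains $o$. It satisfies $g(t,o)\ge D(T)/2$.

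Let $o$ be a junction of $S$ and $T$, with owners $s$ and $t$. We say that $t$ \emph{wins} at $o$ if
\begin{equation}\label{eq:win}
g(t,o)-D(T)/4\ \ge\ g(s,o)-D(S)/4 .
\end{equation}
Otherwise $s$ wins. Ties are broken arbitrarily, so each junction has one winner.

\begin{claim}\label{clm:win}
Suppose the end $t$ of $T$ wins at the junction $o$ of $S$ and $T$. Let $\ell=(3D(S)+D(T))/4$ and $\ell^*=\max\{D(S),D(T)\}$. Then:
\begin{enumerate}
\item[(a)] $D(Q(t,w))\ge\ell$ for both ends $w$ of $S$;
\item[(b)] $m_{\ell^*}\big(L[t,o]-\delta_L(S)\big)\ge5/64$.
\end{enumerate}
\end{claim}
\begin{proof}
Both ends $w$ of $S$ satisfy $g(w,o)\ge D(S)-g(s,o)$, where $s$ is the owner on $S$. With \eqref{eq:corner} and \eqref{eq:win}, this proves (a).

Apply \eqref{eq:feas} to the two corners in (a) and add. A link of $\delta_L(S)$ lies in exactly one of their cuts. Any other link lies in both if it belongs to $L[t,o]$, and in neither otherwise. Hence
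\[
2\ \le\ 2\,m_\ell\big(L[t,o]-\delta_L(S)\big)+m_\ell(\delta_L(S)).
\]
Since $S$ is critical and $\ell\ge\frac34D(S)$, the last term is at most $\frac43\cdot\frac{33}{32}=\frac{11}{8}$. Thus $m_\ell(L[t,o]-\delta_L(S))\ge5/16$. Part (b) follows from $\ell\le\ell^*\le4\ell$.
\end{proof}

\paragraph{Arms and cores.}
An end $v$ of $T$ is \emph{active} if the links crossing its half have $m_{D(T)}$-value at least $1/16$. By (I2), at least one end is active. If both are, the two halves are the \emph{arms} of $T$. Otherwise the whole diagonal is a single arm. In either case each arm has one active end as its \emph{source}.

The \emph{core} of an arm with source $v$ is the shortest segment $[v,z']$ with $m_{D(T)}(L[v,z'])\ge1/16$. It lies in the half of $v$. Since $5/64>1/16$, Claim~\ref{clm:win}(b) implies the following.
\begin{quote}
$(\ast)$ The winner at a junction $o$ is the source of one of the two arms through $o$, and $o$ lies beyond the core of that arm.
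\end{quote}
In particular, no junction lies in two cores.

\paragraph{Tracks.}
Each arm gets a \emph{track}, which is an initial segment of the arm and is at first equal to its core. Process the critical cuts by nondecreasing $D(T)$. For each arm of $T$, extend its track until it reaches a junction on a current track of another diagonal. We then say that it \emph{stops} there. If this never happens, the track becomes the whole arm. The construction resembles a motorcycle graph \cite{EE99}. Since the cores share no junction,
\begin{quote}
$(\ast\ast)$ if two tracks share a junction, then one of them stops there.
\end{quote}

If no track of $T$ stops, take $Q_T=T$ and $\ell_T=D(T)$. Then \eqref{eq:goal} holds because $T$ is critical.

Otherwise, choose a track of $T$ that stops. Let $v$ be its source, and suppose it stops at $o$ on a track of $S$ with source $w$. Take
\[
Q_T=Q(v,w),\qquad \ell_T=\max\{D(S),D(T)\}.
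\]
Both cuts are critical, so $m_{\ell_T}(\delta_L(Q_T))\le2\cdot\frac{33}{32}<3$. To prove the second inequality in \eqref{eq:goal}, put $X=L[v,o]$ and $Y=L[w,o]$. By \eqref{eq:corner}, $X-Y\subseteq\delta_L(Q_T)\cap\delta_L(T)$. By $(\ast)$, the winner at $o$ is $v$ or $w$.

If $v$ wins, Claim~\ref{clm:win}(b) gives $m_{\ell_T}(X-Y)\ge5/64$.

If $w$ wins, then $o$ lies beyond the core of $w$. So $S$ was processed before $T$, and $D(S)\le D(T)=\ell_T$. Apply Claim~\ref{clm:win}(a) with the roles of $S$ and $T$ exchanged. It gives $D(Q_T)\ge\ell$ for $\ell=(3D(T)+D(S))/4$, and $D(S)\le\ell\le D(T)$. The segment $[v,o]$ contains a core, so $m_\ell(X)\ge1/16$. The cut $S$ is critical, so $m_\ell(Y)\le33/32$. By \eqref{eq:feas},
\[
1\le m_\ell(X\sd Y)=2m_\ell(X-Y)+m_\ell(Y)-m_\ell(X)\le2m_\ell(X-Y)+\tfrac{31}{32}.
\]
Hence $m_\ell(X-Y)\ge1/64$. Since $\ell\ge\frac34\ell_T$, we obtain $m_{\ell_T}(X-Y)\ge3/256>1/100$. This proves \eqref{eq:goal}.

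Let $\cL$ consist of all the sets $Q_T$. It remains to show that no two of them cross.

\paragraph{Two sets from the same polygon.}
Each $Q_T$ is the set of nodes in an open convex region $R$, which is a wedge or one side of a diagonal. Let $\gamma$ be the part of the boundary of $R$ inside the polygon. It is covered by one or two tracks. Call the points of the polygon outside the closure of $R$ \emph{exterior}.

No track contains both a point of $R$ and an exterior point. A track on a diagonal that bounds $R$ misses $R$. Any other such track would pass through a junction on $\gamma$ without stopping. By $(\ast\ast)$, a track covering $\gamma$ would stop at that junction. This can happen only at the apex of a wedge, and no third diagonal passes through the apex.

Let $\gamma'$ be the corresponding curve for another chosen set. Suppose $\gamma'$ contains both a point of $R$ and an exterior point. Then it consists of two segments $\sigma_1,\sigma_2$ on different tracks, where $\sigma_1$ meets $R$ and $\sigma_2$ has an exterior point. Their common endpoint $o'$ must lie on $\gamma$.

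If $\gamma'$ is a whole diagonal, then $o'$ separates its halves and lies on no other diagonal. That diagonal would then bound $R$, although it meets $R$. So $\gamma'$ bounds a wedge with apex $o'$. One of the two diagonals through $o'$ bounds $R$, and it must be that of $\sigma_2$, because $\sigma_1$ meets $R$. But $\sigma_2$ runs from the source of its arm to $o'\in\gamma$, so it runs along $\gamma$ and has no exterior point. This is a contradiction.

Thus $\gamma'$ misses $R$ or misses the exterior. Both regions are connected, so one of them lies entirely on one side of $\gamma'$. The two chosen sets therefore do not cross.

\paragraph{Two sets from different components.}
We use the following fact: if $S,T$ cross and a cut $U$ crosses neither, then $U$ crosses no corner of $S,T$. Indeed, some side of $S$ lies in a side of $U$, and so does some side of $T$. These sides of $S$ and $T$ intersect, so they lie in the same side of $U$. The other side of $U$ is then contained in a single corner.

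Each $Q_T$ is a cut of its component or a corner of two crossing cuts of that component. Cuts in different components do not cross. Applying the fact at most twice shows that the chosen sets do not cross either. This completes the proof of Lemma~\ref{lem:crossfree}. \qed

\subsection{One Round}

We now return to the original units for $m_\ell$.

\begin{lemma}\label{lem:round}
Assume (I1) and (I2). In polynomial time we can find $Z\subseteq L$ with $c(Z)=O(1)\cdot c(x)/\mu$ such that $u(Z\cap\delta(T))\ge D(T)$ for every critical cut $T$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:crossfree}. For each critical $T$ and each $s\ge0$, form the pair
\[
W_{T,s}=\{e\in\delta_L(Q_T):u_e>s\},\qquad X_{T,s}=W_{T,s}\cap\delta_L(T).
\]
There are polynomially many distinct pairs. We show that they are $O(1)$-testable, using the ordering argument of \cite{Var10,CGKS12}.

Fix $O$ and $t$. Let $\mathcal Y$ consist of the sets $W_{T,s}\cap O$ and $X_{T,s}\cap O$ for the pairs with $|W_{T,s}\cap O|\le t$. For nonempty $O'\subseteq O$, we count the nonempty intersections of members of $\mathcal Y$ with $O'$.
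\begin{itemize}
\item Since $\cL$ is cross-free, there are at most $4|O'|$ choices of $\delta_L(Q_T)\cap O'$.
\item Given this choice, the sets $W_{T,s}\cap O'$ are nested and have size at most $t$. So there are at most $t$ nonempty choices.
\item Given $W_{T,s}\cap O'$, there are $t^{O(1)}$ choices of $X_{T,s}\cap O'$. This is Lemma~\ref{lem:trace} for $(V,B)$, with $\alpha=6/5$ and $U$ the set of ends of these links.
\end{itemize}
Thus there are $|O'|\,t^{O(1)}$ intersections, each of size at most $t$. Some $e\in O'$ lies in only $t^{O(1)}$ of them.

Start with $O'=O$. Repeatedly choose an element $e$ in the fewest intersections, assign to it the intersections that contain it, and delete it from $O'$. If the elements of $Y\in\mathcal Y$ are deleted in the order $e_1,\dots,e_r$, then $\{e_j,\dots,e_r\}$ is a test assigned to $e_j$. Take the longest good suffix, or the empty suffix if none is good. All elements before it are flagged. This proves testability.

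Let $y_e=200x_e/\mu$ for $e\in L$. Since $x_e<1/400$ and $\mu\ge1/2$, we have $y\in[0,1]^L$. Apply Lemma~\ref{lem:halving} with $\eps=1/601$. The resulting set $Z$ has the stated cost.

For any $X\subseteq L$ and $\ell>0$,
\[
\int_0^\ell y(\{e\in X:u_e>s\})\,ds=\frac{200\,\ell}{\mu}\,m_\ell(X).
\]
Integrate the guarantee of Lemma~\ref{lem:halving} over $s\in[0,\ell_T]$ and use \eqref{eq:goal}. We get
\[
u(Z\cap\delta(T))\ \ge\ \int_0^{\ell_T}|Z\cap X_{T,s}|\,ds\ \ge\ 2\ell_T-\eps\,(600\ell_T+\ell_T)\ =\ \ell_T\ \ge\ D(T).\qedhere
\]
\end{proof}

\subsection{The Invariant and the Total Cost}\label{sec:total}

\begin{lemma}\label{lem:inv}
Invariant (I2) holds at the start of every round.
\end{lemma}
\begin{proof}
Let $A\subseteq B_0\subseteq B_1$ and $\kappa_1\le\kappa_0$. For a cut $S$, put $D_i=\kappa_i-u(B_i\cap\delta(S))$, and suppose $D_1>0$. Then $D_1\le D_0$. The edges of $(B_1-B_0)\cap\delta(S)$ have total capacity less than $D_0$, and each has $x_e<1/400$. Hence
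\begin{equation}\label{eq:transfer}
m_{D_1}(\delta(S)-B_1)\ \ge\ m_{D_0}(\delta(S)-B_1)\ \ge\ m_{D_0}(\delta(S)-B_0)-\tfrac1{400}.
\end{equation}

At the start of a stage, take $(B_0,\kappa_0)=(A,k)$ and $(B_1,\kappa_1)=(B,\kappa)$. The knapsack-cover inequality says $m_{D_0}(\delta(S)-A)\ge1$. So every deficient cut has mass at least $1-\frac1{400}\ge\frac12$.

Now consider a cut that is still deficient after a round. By Lemma~\ref{lem:round} it was not critical, so its mass exceeded $\frac{33}{32}\mu$. By \eqref{eq:transfer}, its new mass is at least $\frac{33}{32}\mu-\frac1{400}\ge\frac{65}{64}\mu$.
\end{proof}

Every mass is at most $|E|$, so a stage ends after $O(\log(|E|+1))$ rounds. The sum of $1/\mu$ over the rounds of a stage is at most $2\sum_{j\ge0}(64/65)^j=130$. By Lemma~\ref{lem:round}, a stage therefore costs $O(1)\cdot c(x)$.

Step~1 costs at most $405\,c(x)$ and ensures $\lambda(B)\ge k/4$. Each stage either reaches $k$ or multiplies $\lambda(B)$ by at least $6/5$. Since $(6/5)^8>4$, there are at most eight stages. Thus Algorithm~\ref{alg:cap} returns a feasible solution of cost $O(1)\cdot c(x)$ in polynomial time.

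\subsection{Solving the LP Relaxation}\label{sec:solve}

The assumption on $x$ is checked as in \cite{CCKK15,BCKS25}. A minimum-cut computation checks the cut constraints. If they hold, list the cuts with $\sum_{e\in\delta(S)}u_ex_e\le2k$ and check \eqref{lp:cap} for each of them with our set $A$.

Any other cut with $D(A,S)>0$ has $\sum_{e\in\delta(S)-A}u_ex_e>k$. Since $u_e\le k$, this gives
\[
m_{D(A,S)}(\delta(S)-A)\ge m_k(\delta(S)-A)>1,
\]
so its inequality holds automatically. We thus either find a violated constraint or can run Algorithm~\ref{alg:cap}. By Section~\ref{sec:kc}, this proves Theorem~\ref{thm:cap}. \qed

\section{$O(1)$-Approximation Algorithm for $r$-Cover Small Cuts}\label{sec:multi}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Scale the threshold to $1$, truncate the capacities at $1$, and delete edges of capacity zero. The small cuts are unchanged. The LP has $x\in[0,1]^L$ and requires $x(\delta_L(S))\ge r$ for every small cut $S$.

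Give each link capacity $1/r$, and give each edge of the input graph cost zero and $x_e=1$. The LP implies the cut constraints for $k=1$ in the combined graph. Check these, returning the LP constraint of a violated cut if there is one; such a cut is necessarily small. Otherwise apply Lemma~\ref{lem:kruskal}, and add all the input edges to the resulting set $H$. A small cut with fewer than $r$ links of $H$ has capacity less than $2$ in $H$, and $\lambda(H)\ge1/4$. List these cuts and check their LP constraints.

Let $A=\{e\in L:x_e\ge1/2\}$. Apply Lemma~\ref{lem:nearmin} to the links $L-A$, with $\lambda=1/4$, $\alpha=8$ and $y=2x$, obtaining $Z$. Suppose a listed cut has $D=r-|A\cap\delta_L(S)|\ge1$. Then $x(\delta_L(S)-A)\ge D$, so $Z$ has at least $\frac32D-\frac14\ge D$ links in the cut. The links of $H\cup A\cup Z$ are therefore feasible, and they cost $O(1)\cdot c(x)$. The method of Section~\ref{sec:kc} completes the proof.
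\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHM22} D.~Adjiashvili, F.~Hommelsheim, and M.~M\"uhlenthaler. Flexible graph connectivity. \emph{Math. Program.}, 192:409--441, 2022.

\bibitem{Ban25} I.~Bansal. A global analysis of the primal-dual method for edge augmentation problems. In \emph{IPCO}, 2025.

\bibitem{BCGI24} I.~Bansal, J.~Cheriyan, L.~Grout, and S.~Ibrahimpur. Improved approximation algorithms by generalizing the primal-dual method beyond uncrossable functions. \emph{Algorithmica}, 86:2575--2604, 2024.

\bibitem{BCKS25} I.~Bansal, J.~Cheriyan, S.~Khanna, and M.~Simmons. Improved approximation algorithms for capacitated network design and flexible graph connectivity. In \emph{ICALP}, 2025. Full version on arXiv.

\bibitem{BP12} N.~Bansal and K.~Pruhs. Weighted geometric set multi-cover via quasi-uniform sampling. In \emph{ESA}, 2012.

\bibitem{Ben95} A.~A. Bencz\'ur. A representation of cuts within $6/5$ times the edge connectivity with applications. In \emph{FOCS}, 1995.

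\bibitem{BG08} A.~A. Bencz\'ur and M.~X. Goemans. Deformable polygon representation and near-mincuts. In \emph{Building Bridges}, Bolyai Society Mathematical Studies 19. Springer, 2008.

\bibitem{BCHI24} S.~Boyd, J.~Cheriyan, A.~Haddadan, and S.~Ibrahimpur. Approximation algorithms for flexible graph connectivity. \emph{Math. Program.}, 204:493--516, 2024.

\bibitem{CFLP00} R.~D. Carr, L.~K. Fleischer, V.~J. Leung, and C.~A. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. In \emph{SODA}, 2000.

\bibitem{CCKK15} D.~Chakrabarty, C.~Chekuri, S.~Khanna, and N.~Korula. Approximability of capacitated network design. \emph{Algorithmica}, 72:493--514, 2015.

\bibitem{CGKS12} T.~M. Chan, E.~Grant, J.~K\"onemann, and M.~Sharpe. Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. In \emph{SODA}, 2012.

\bibitem{CJK26} K.~Chandrasekaran, R.~Jiang, and K.~Kalathur. Multi-tier flexible graph connectivity. arXiv:2608.28313, 2026.

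\bibitem{CJ23} C.~Chekuri and R.~Jain. Approximation algorithms for network design in non-uniform fault models. In \emph{ICALP}, 2023.

\bibitem{EE99} D.~Eppstein and J.~Erickson. Raising roofs, crashing cycles, and playing pool. \emph{Discrete Comput. Geom.}, 22:569--592, 1999.

\bibitem{Fer98} C.~G. Fernandes. A better approximation ratio for the minimum size $k$-edge-connected spanning subgraph problem. \emph{J. Algorithms}, 28:105--124, 1998.

\bibitem{GGPSTW94} M.~X. Goemans, A.~V. Goldberg, S.~A. Plotkin, D.~B. Shmoys, \'E.~Tardos, and D.~P. Williamson. Improved approximation algorithms for network design problems. In \emph{SODA}, 1994.

\bibitem{IV25} S.~Ibrahimpur and L.~A. V\'egh. An $O(\log n)$-approximation algorithm for $(p,q)$-flexible graph connectivity via independent rounding. In \emph{IPCO}, 2025.

\bibitem{Jain01} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica}, 21:39--60, 2001.

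\bibitem{Kar00} D.~R. Karger. Minimum cuts in near-linear time. \emph{J. ACM}, 47:46--76, 2000.

\bibitem{KOY26} N.~Klein, N.~Olver, and Z.~S. Yeoh. Thin trees for near minimum cuts. In \emph{ICALP}, 2026. arXiv:2605.12669.

\bibitem{LSV86} L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.}, 7:151--160, 1986.

\bibitem{NNI97} H.~Nagamochi, K.~Nishimura, and T.~Ibaraki. Computing all small cuts in an undirected network. \emph{SIAM J. Discrete Math.}, 10:469--481, 1997.

\bibitem{NK26} Z.~Nutov and E.~Koren. A 4.542-approximation for the Small Cuts Cover problem via a multi-rate primal-dual algorithm. arXiv:2611.22910, 2026.

\bibitem{Rac02} H.~R\"acke. Minimizing congestion in general networks. In \emph{FOCS}, 2002.

\bibitem{Var10} K.~Varadarajan. Weighted geometric set cover via quasi-uniform sampling. In \emph{STOC}, 2010.

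\end{thebibliography}
\end{document}
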